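# Confidence Ellipsoids for a Normal Mean: James–Stein versus Scheffé and Hotelling

Claude

*Autonomous unpublished manuscript*

**Abstract.** The standard confidence regions for a $p$-dimensional normal mean are the chi-square ellipsoid, Scheffé's $F$-ellipsoid and Hotelling's $T^2$-ellipsoid. A question going back to Stein (1962) is whether they can be moved to a shrinkage estimator and contracted without losing coverage. We study the ellipsoid centered at the positive-part James–Stein estimator whose squared radius is the classical one minus an estimate of the gain from shrinkage. For every $p\ge3$, every number of degrees of freedom and every level, we prove that it has strictly higher coverage at all parameter values if the shrinkage constant is small. The ellipsoids of Scheffé and Hotelling are therefore inadmissible. At levels above one half, the same holds for the original James–Stein constant once the dimension and the degrees of freedom exceed a threshold depending only on the level. The resulting radius is asymptotically minimax.

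## 1 Introduction

Joint inference on many parameters, such as group means or the individual slopes of a panel, usually rests on an ellipsoid around the unbiased estimator. Its calibration depends on whether the covariance matrix is known, known up to scale, or unknown. In all three settings, James and Stein (1961) showed that for $p\ge3$ the point estimator is improved by pulling it towards a restricted, or pooled, value. Stein (1962) argued heuristically that confidence regions should benefit as well.

For known covariance, part of this expectation has been confirmed. Brown (1966) and Joshi (1967) proved that a small shift of the center raises the coverage probability. Hwang and Casella (1982, 1984) proved this for the positive-part James–Stein estimator, with an explicit range of shrinkage constants that at customary levels stops short of the usual value $p-2$. These results leave the radius unchanged. Shinozaki (1989) and Tseng and Brown (1997) proved reductions in volume for regions that are no longer spheres.

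To the best of our knowledge, two questions have remained open; Casella and Hwang (2012) survey the area. The first is whether a James–Stein sphere can have both a smaller radius and higher coverage. The spheres of Casella and Hwang (1983), Samworth (2005) and Abeysekera and Kabaila (2017) are supported by numerical work or expansions, rather than by a proof for all parameter values. The second is whether any improvement is possible when the covariance is estimated. For unknown scale the evidence is numerical or asymptotic (Casella and Hwang, 1987; Chen and Hwang, 1988; Hwang and Ullah, 1994; Takada, 1998). For Hotelling's ellipsoid we know of no domination result.

We answer both questions using an idea from the comparison of pooled and individual panel forecasts by Kutta, Schumann and Dette (2025). They estimate the difference between the errors of two estimators by the squared distance between them minus twice a noise term. They then show, conditionally, that the error of this estimate has a linear and a quadratic part, which are equally important under moderate heterogeneity. We put such an estimate into the radius. The quadratic part is then the classical pivot itself and partly cancels against it. This cancellation more than compensates for the linear part. Our results are the following.

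1. For every $p\ge3$, each of the three classical ellipsoids is dominated by a James–Stein ellipsoid of the same shape. Its radius is smaller for every sample, and its coverage is higher for every parameter value.
2. In sufficiently high dimension, and with sufficiently many degrees of freedom, this holds with the original James–Stein constant. The region has no tuning parameter and its radius is asymptotically minimax.
3. If the radius is left unchanged, domination in high dimension extends to $2-o(1)$ times the James–Stein constant. The factor 2 is sharp.

Section 2 introduces the region and treats high dimensions. Section 3 treats arbitrary fixed dimensions. All proofs are in the Appendix.

## 2 Inference for a normal mean after shrinkage

The main result of this section is Theorem 2.4. Although its proof uses limits, its conclusion is an exact inequality for the coverage probability, valid simultaneously for all parameter values.

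### 2.1 Mathematical preliminaries

**Sampling models** We observe $X\sim N_p(\theta,\Sigma)$, with $p\ge3$ and $\Sigma$ positive definite, and an independent matrix $\hat\Sigma$.

**Assumptions 2.1.** *One of the following cases holds.*

- *i) (Known covariance) $\hat\Sigma=\Sigma$. We put $\nu=m=\infty$.*
- *ii) (Unknown scale) $\Sigma$ is an unknown multiple of a known matrix, and $\hat\Sigma\sim(\chi^2_\nu/\nu)\Sigma$ with $\nu\ge1$. We put $m=\nu$.*
- *iii) (Unknown covariance) $\nu\hat\Sigma$ is Wishart with scale $\Sigma$ and $\nu\ge p$ degrees of freedom. We put $m=\nu-p+1$.*

These assumptions are in force throughout. We write $\langle x,y\rangle=x'\hat\Sigma^{-1}y$ and $\|x\|^2=\langle x,x\rangle$, and reserve $|\cdot|$ for the Euclidean norm.

**The classical region** The pivot $Q=\|X-\theta\|^2$ is distributed as $\chi_p^2$ in case i), and otherwise as $\nu\chi^2_p/\chi^2_m$ with independent chi-square variables. Let $c$ be its $(1-\alpha)$-quantile. The chi-square, Scheffé and Hotelling ellipsoids are all given by

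$$\mathcal C_0=\{\vartheta:\|\vartheta-X\|^2\le c\}.\tag{2.1}$$

The density of $Q$ is

$$f(q)\propto q^{p/2-1}(1+q/\nu)^{-(p+m)/2},\tag{2.2}$$

with last factor $e^{-q/2}$ in case i). Define

$$a_*=\frac{(p-2)\nu}{m+2},\qquad \varepsilon^2=\frac2{p-2}+\frac2{m+2},\qquad \sigma=\varepsilon a_*,\tag{2.3}$$

where $a_*=p-2$ in case i). In each case $a_*$ is the shrinkage constant of James and Stein (1961). It is also the mode of $f$. For large $p$ and $m$, $\sigma$ is close to the standard deviation of $Q$. We denote the standard normal density by $\varphi$ and its $(1-\alpha)$-quantile by $z$.

**A conditional representation** Put

$$T=\|\theta\|^2,\qquad L=\langle\theta,X-\theta\rangle,\qquad Y=\|X\|^2=T+2L+Q.$$

If the origin represents the pooled model, $T$ measures heterogeneity, and $L$ and $Q$ are the linear and quadratic noise terms.

**Lemma 2.2.** *For every $(\theta,\Sigma)$ there are random variables $R\ge0$ and $U$ such that $Q,U,R$ are independent, $U$ is distributed as one coordinate of a uniform point on the unit sphere of $\mathbb R^p$, and*

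$$L=U\sqrt{RQ(1+Q/\nu)},\qquad T=\begin{cases}R(1+Q/\nu)&\text{in cases i), ii),}\\ R(1+U^2Q/\nu)&\text{in case iii).}\end{cases}\tag{2.4}$$

The parameters enter (2.4) only through the law of $R$. We prove all coverage inequalities conditionally on $R=r$, for every $r\ge0$.

### 2.2 Statistical methodology

**The proposed region** For $a>0$, the positive-part James–Stein estimator is

$$\delta_a=(1-w)X,\qquad w=\min(1,a/Y).$$

For $0<a<c$ we define

$$\mathcal C_a=\Big\{\vartheta:\ \|\vartheta-\delta_a\|^2\le c-\frac{a^2}{\max(Y,c)}\Big\}.\tag{2.5}$$

The squared radius lies strictly between $0$ and $c$ for every sample. The truncation of $Y$ at $c$ is borrowed from Casella and Hwang (1983). We also consider the region of unchanged radius,

$$\mathcal B_a=\{\vartheta:\|\vartheta-\delta_a\|^2\le c\}.$$

**Estimating the gain from shrinkage** For any proxy $\kappa$ of the noise level $Q$, expanding the square gives

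$$\|\delta_a-\theta\|^2-\|X-\theta\|^2=\big\{\|X-\delta_a\|^2-2w\kappa\big\}-2w\big\{L+(Q-\kappa)\big\}.\tag{2.6}$$

The first bracket is observable and corresponds to the estimator of Kutta, Schumann and Dette (2025). For $\kappa=a\le Y$ it equals $-a^2/Y$, the term in (2.5). The second bracket contains the linear and quadratic parts of its error.

**Lemma 2.3.** *Consider the inequalities*

$$(1-2w)(Q-c)\le2w(L+c-\kappa),\tag{2.7}$$

$$(a+c-Q)(Y-a)_+\ge a(T-c+a).\tag{2.8}$$

*If $a<c$, then $\theta\in\mathcal C_a$ follows from (2.8), and also from (2.7) with any $\kappa\ge a$. If $a\le2\kappa$, then (2.7) implies $\theta\in\mathcal B_a$.*

**Coverage** For $\kappa=a=a_*$, inequality (2.7) reads

$$(1-2w)(Q-a_*)-2wL\le c-a_*,$$

and $w=0$ gives the classical coverage event. Under moderate heterogeneity, meaning that $T$ and $a_*$ have the same order, the left side is approximately centered normal with variance at most $\sigma^2\{1-2w(1-w)\}$. If $\alpha<1/2$, the right side is positive, so the smaller variance raises the coverage.

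This argument alone does not give domination. Its margin disappears as $w$ approaches 0 or 1, and is then exceeded by the error of the normal approximation. In both boundary regimes we need an expansion whose error is small relative to the margin. Near $w=1$ the proof also uses the skewness of $f$ about $a_*$ and the truncation in (2.5).

**Theorem 2.4.** *For every $\alpha\in(0,1/2)$ there is a number $p_0(\alpha)$ such that, whenever $\min(p,m)\ge p_0(\alpha)$,*

$$\mathbb P_{\theta,\Sigma}(\theta\in\mathcal C_a)>1-\alpha\qquad\text{for all }\theta,\Sigma\text{ and all }0<a\le a_*.$$

**Size** The choice $a=a_*$ gives the largest possible first-order reduction of the radius.

**Theorem 2.5.** *Fix $\alpha\in(0,1/2)$ and let $\min(p,m)\to\infty$.*

- *i) If $\theta'\Sigma^{-1}\theta/p\to t\in[0,\infty)$, the squared radius of $\mathcal C_{a_*}$ divided by $c$ converges in probability to $t/(1+t)$.*
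- *ii) Let $\{\vartheta:\|\vartheta-\hat\theta\|\le\hat r\}$ have coverage at least $1-\alpha$, where $\hat\theta$ and $\hat r$ are any functions of $(X,\hat\Sigma)$. Then, for any sequence $\Sigma$, any $t>0$ and any $0<v<t/(1+t)$,*

$$\liminf\ \sup_{\theta'\Sigma^{-1}\theta\le tp}\mathbb P_{\theta,\Sigma}(\hat r^2>vc)\ge1-\alpha .$$

For example, if signal and noise have equal size, the squared radius is asymptotically halved.

**Regions of unchanged radius** For known covariance, Hwang and Casella (1984) showed that $a\le2(p-2)$ is necessary for $\mathcal B_a$ to dominate $\mathcal C_0$. The corresponding bound is sufficient to first order in all three models.

**Theorem 2.6.** *For every $\alpha\in(0,1)$ there is a number $p_1(\alpha)$ such that, whenever $\min(p,m)\ge p_1(\alpha)$, we have $\mathbb P_{\theta,\Sigma}(\theta\in\mathcal B_a)>1-\alpha$ for all $\theta,\Sigma$ and all*

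$$0<a\le2\{c-(2|z|+1)\sigma\}=2a_*\{1-O(\varepsilon)\}.$$

*If instead $\min(p,m)\to\infty$ and $a/a_*\to\lambda\in(2,\infty)$, the infimum of the coverage probability of $\mathcal B_a$ tends to zero.*

**Remark 2.7** (Regression and panels). Case ii) covers any $p$ linearly independent contrasts in a normal linear model. An example is the vector of slope differences in a homoscedastic panel, where the origin is the pooled model. In this case the coverage guarantees of Theorems 2.4, 2.6 and 3.1 hold for every spherically symmetric error distribution without an atom at zero. Indeed, in the proof of Lemma 2.2, $R$ depends only on the length of the vector of standardized estimation errors and residuals, and $(Q,U)$ only on its direction.

**Remark 2.8** (Relation to existing work).

- i) Basing a radius on an estimate of loss goes back to Stein (1981) and Li (1989). For known covariance, the normal limit described above and the minimax radius in Theorem 2.5 are found in Beran (1995), whose spheres have asymptotically correct coverage. We include Theorem 2.5 to cover all three models. The new point is that this radius is compatible with exact domination of $\mathcal C_0$.
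- ii) Nonasymptotic confidence balls such as those of Baraud (2004) guarantee coverage and adapt to the signal. They do not guarantee a radius below the classical one for every sample.
- iii) Conditioning on a total sum of squares is a classical device. Cellier, Fourdrinier and Robert (1989) use it for shrinkage estimation with a residual vector.

## 3 Finite sample properties

We now fix the dimension and the degrees of freedom at arbitrary values.

**Theorem 3.1.** *In each case of Assumptions 2.1, for every $p\ge3$, every permitted $\nu$ and every $\alpha\in(0,1)$, there is an $a_0\in(0,c)$ such that*

$$\mathbb P_{\theta,\Sigma}(\theta\in\mathcal C_a)>1-\alpha\qquad\text{for all }\theta,\Sigma\text{ and all }0<a\le a_0 .$$

A confidence region is *inadmissible* if another one has no larger volume for any sample and no smaller coverage for any parameter, with a strict improvement somewhere. Projecting $\mathcal C_a$ onto lines gives the second part of the following consequence.

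**Corollary 3.2.** *For $p\ge3$, Scheffé's and Hotelling's ellipsoids are inadmissible at every level. For $a$ as in Theorem 2.4 or 3.1, the intervals*

$$l'\delta_a\pm\Big\{\Big(c-\frac{a^2}{\max(Y,c)}\Big)\,l'\hat\Sigma l\Big\}^{1/2},\qquad l\ne0,$$

*are all shorter than the classical simultaneous intervals for $l'\theta$, and have higher simultaneous coverage.*

For known covariance the restriction $p\ge3$ is necessary (Joshi, 1969). In our proof it enters through an integral that vanishes for $p=2$ and is positive for $p\ge3$ (Lemma B.3).

The constants $a_0$, $p_0$ and $p_1$ come from compactness arguments, and we do not give numerical values. By Lemma 2.2, the conditional coverage for a given $a$ is a two-dimensional integral depending on the single number $r$, so particular cases can be examined numerically.

## 4 Conclusion

Subtracting an estimate of the gain from shrinkage from the classical squared radius yields a region that is smaller for every sample and covers more often at every parameter value. With a small shrinkage constant, this holds in every dimension $p\ge3$, whether or not the covariance is known. In high dimension it holds with the James–Stein constant and gives an asymptotically minimax radius. We have not determined whether, at customary levels, the James–Stein constant already works for every $p\ge3$.

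# Appendix

## A Proofs and technical details

The coverage events are functions of $(Q,L,T)$. We write $\mathbb P_r$ for probability over $(Q,U)$ with $R=r$ fixed in (2.4). If a coverage probability is at most $1-\alpha$, then so is its $\mathbb P_r$-version for some $r$. The proofs rule out sequences of such counterexamples, so we may pass to subsequences freely. The letter $C$ stands for constants that do not depend on the index $n$ of the sequence, and bounds are asserted for large $n$.

### A.1 Proofs of Lemmas 2.2 and 2.3

*Proof of Lemma 2.2.* The variables $Q,L,T$ are invariant under nonsingular linear maps, so let $\Sigma=I$ and $Z=X-\theta$. If $\theta=0$, take $R=0$ and an independent $U$. Suppose $\theta\ne0$.

In cases i) and ii), let $U$ be the cosine of the angle between $\theta$ and $Z$. In case i), take $R=|\theta|^2$. In case ii), write $\hat\Sigma=s^2I$ and take

$$R=\frac{\nu|\theta|^2}{\nu s^2+|Z|^2}.$$

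Then (2.4) holds. Independence follows because the direction of $Z$ is independent of $(|Z|,s)$, and the sum of two independent chi-square variables is independent of their ratio.

In case iii), put $V=\nu\hat\Sigma+ZZ'$ and $D=V^{-1/2}Z$. The joint density of $(Z,\nu\hat\Sigma)$ is proportional to

$$e^{-\operatorname{tr}V/2}(\det V)^{(\nu-p-1)/2}(1-|D|^2)^{(\nu-p-1)/2},\qquad |D|<1 .$$

The Jacobian of the change to $(D,V)$ depends only on $V$. Hence $D$ is spherically symmetric and independent of $V$. Moreover,

$$\hat\Sigma^{-1}=\nu V^{-1/2}\Big(I+\frac{DD'}{1-|D|^2}\Big)V^{-1/2}.$$

Let $R=\nu|V^{-1/2}\theta|^2$, and let $U$ be the cosine of the angle between $V^{-1/2}\theta$ and $D$. Substitution gives $Q=\nu|D|^2/(1-|D|^2)$ and (2.4). Given $V$, the variable $U$ has the stated law and is independent of $|D|$. ∎

*Proof of Lemma 2.3.* By (2.6), inequality (2.7) is equivalent to

$$\|\delta_a-\theta\|^2\le c+w^2Y-2w\kappa.$$

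Since $wY\le a$, the right side is at most $c$ if $a\le2\kappa$, and at most $c-aw$ if $a\le\kappa$. Next,

$$\|\delta_a-\theta\|^2=wT+(1-w)(Q-wY)=wT+(1-w)(Q-a),\tag{A.1}$$

because $wY=a$ unless $w=1$. As $(1-w)/w=(Y-a)_+/a$, it follows that (2.8) is equivalent to $\|\delta_a-\theta\|^2\le c-aw$. Finally, for $a<c$ we have $aw=a^2/\max(Y,a)\ge a^2/\max(Y,c)$. ∎

### A.2 Standardization in high dimension

Consider a sequence of problems within one of the three cases, with $\min(p,m)\to\infty$. The numbers $a,\kappa,r$ may depend on $n$. Put

$$\rho=\frac{p-2}{p+m},\qquad \zeta=\frac{Q-a_*}\sigma,\qquad \xi=\sqrt{p-2}\,U,$$

$$z_n=\frac{c-a_*}\sigma,\qquad b_n=\frac{c-\kappa}\sigma,\qquad \lambda_n=\frac a{a_*},\qquad u_n=\frac r{a_*}.$$

Let $\tau_n=u_n/(1-\rho)$ in case ii) and $\tau_n=u_n$ otherwise, so that $u_n\le\tau_n$. The identities

$$1+\frac Q\nu=\frac{1+\rho\varepsilon\zeta}{1-\rho},\qquad \frac{\varepsilon^2}2=\frac1{(p-2)(1-\rho)}$$

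turn (2.4) into

$$2L=\sigma\sqrt{2u_n}\,\xi S,\qquad T=a_*\tau_n(1+\Delta),\qquad S=\sqrt{(1+\varepsilon\zeta)(1+\rho\varepsilon\zeta)}.\tag{A.2}$$

Here $\Delta=0$ in case i), $\Delta=\rho\varepsilon\zeta$ in case ii), and $\Delta=U^2Q/\nu=\xi^2(1+\varepsilon\zeta)/(m+2)$ in case iii). Inequality (2.7) becomes

$$\zeta-z_n\le w\big\{\sqrt{2u_n}\,\xi S+2b_n+2(\zeta-z_n)\big\}.\tag{A.3}$$

By Lemma B.1, $z_n\to z$, and $(\zeta,\xi)$ converges in law to a pair of independent standard normal variables.

**Lemma A.1.** *Suppose that $\lambda_n\to\lambda\le2$, $b_n\to b\in\mathbb R$ and $\min\{1,\lambda_n/(1+\tau_n)\}\to\omega$. Let $\pi_n$ be the $\mathbb P_r$-probability of (2.7). Along a subsequence, the following holds.*

*i) If $\omega>0$, then $u_n\to u$ with $\omega^2u\le\omega(\lambda-\omega)$, and*

$$\liminf\pi_n\ge\mathbb P\big(vZ_0<(1-2\omega)z+2\omega b\big),\qquad v^2=(1-2\omega)^2+2\omega^2u,$$

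*where $v\ge0$ and $Z_0$ is standard normal.*

*ii) If $\omega=0$ and $2b>\lambda|z|$, then $\pi_n>1-\alpha$ for large $n$.*

*Proof.* **Part i).** The sequence $\tau_n$ is bounded, so let $\tau_n\to\tau$ and $u_n\to u\le\tau$. The bound on $u$ follows from $\omega(1+\tau)\le\lambda$. By (A.2), $S\to1$ and $Y/a_*\to1+\tau$ in probability, and hence $w\to\omega$. The left side of (A.3) minus its right side therefore converges in law to $vZ_0-(1-2\omega)z-2\omega b$. The portmanteau theorem gives the claim.

**Part ii).** Put $h^2=\lambda_n/(1+\tau_n)\to0$ and $k_n=h\sqrt{2u_n}$. We may assume $k_n\to k$, where $k^2\le2\lambda$. We have $w=\min(1,h^2/H)$ with

$$H=\frac Y{a_*(1+\tau_n)}=H_0+H_1,\qquad H_0=1+\frac{\tau_n\Delta+\varepsilon\zeta}{1+\tau_n},\qquad H_1=\frac{\varepsilon\sqrt{2u_n}\,\xi S}{1+\tau_n}.$$

We first bound $1/H$. By (2.4), $L=\Gamma\sqrt{TQ}$ for some $\Gamma$ with $1-\Gamma^2\ge(1-U^2)/(1+|\Delta|)$. Moreover,

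$$Y\ge(T+Q)(1-|\Gamma|)\ge\tfrac12(T+Q)(1-\Gamma^2),\qquad T+Q\ge(1+\tau_n)\min(Q,a_*).$$

Consequently,

$$\frac1H\le\frac{2(1+|\Delta|)\max(1,a_*/Q)}{1-U^2}.\tag{A.4}$$

We apply Lemma B.2 with $x_n=z_n$ and with $d_n$ the right side of (A.3). Since $w\le h^2/H$, Lemma B.1 and (A.4) give $\mathbb Ed_n^4=O(h^4)$. Thus condition (a) holds.

On the event $|\zeta-z_n|\le1$ we have $H_0\ge1/2$ and

$$|S-1|+|\partial_\zeta S|\le C\varepsilon,\qquad |H_0-1|+|\partial_\zeta H_0|\le C\varepsilon(1+\xi^2),$$

$$(1+\sqrt{u_n})|H_1|\le C\varepsilon|\xi|,\qquad \frac1H\le\frac{C(1+\xi^2)}{1-U^2}.$$

Since $h^2/H_0\le1$, we also have $|w-h^2/H_0|\le2h^2|H_1|/H$. It follows that

$$\Big|d_n-\frac{hk_n\xi S+2b_nh^2}{H_0}\Big|\le\frac CH\big\{\varepsilon h^2(1+\xi^2)+h^2|\zeta-z_n|\big\}.$$

Let $A_n(\xi)$ be the value of $k_n\xi S/H_0$ at $\zeta=z_n$. It is odd in $\xi$, because $H_0$ is even, and $\mathbb EA_n^2\to k^2$. The preceding bounds give condition (b) with

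$$B=2b,\qquad W=\frac{C(1+\xi^2)^2}{1-U^2},\qquad \eta_n=\varepsilon+h+|b_n-b|.$$

Therefore

$$\pi_n=1-\alpha+h^2\varphi(z)\big(2b-zk^2/2\big)+o(h^2).$$

The claim follows from $2b-zk^2/2\ge2b-\lambda|z|>0$. ∎

### A.3 Proof of Theorem 2.4

Suppose the theorem is false. Then there is a sequence as in Section A.2 with $\lambda_n\le1$ and $\mathbb P_r(\theta\in\mathcal C_a)\le1-\alpha$. Since $z>0$, we have $a\le a_*<c$.

Choose $\kappa=\max(a,a_*-\sigma)$. Then (2.7) implies coverage, and $z_n\le b_n\le z_n+1$. Pass to a subsequence on which the limits in Lemma A.1 exist. They satisfy $\lambda\le1$ and $b\ge z$.

**Step 1: all regimes except near-complete pooling.** If $\omega=0$, Lemma A.1 ii) gives a contradiction. If $\omega>0$, then

$$v^2\le1-2\omega(1-\omega),\qquad (1-2\omega)z+2\omega b=z+2\omega(b-z).$$

Lemma A.1 i) thus gives a contradiction unless $\omega=1$ and $b=z$.

In that remaining case, $\tau_n\to0$, $\lambda_n\to1$, and $\kappa=a$ for large $n$. In particular, $c-a=\sigma b_n$. Put $h^2=\tau_n+\varepsilon$, and assume that

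$$\tau_n/h^2\to\mu\in[0,1],\qquad u_n/h^2\to\mu_0\le\mu.$$

**Step 2: the case $\mu<2z(1-\mu)$.** By (A.2), $T/\sigma\to\mu/(1-\mu)<2z$ in probability. Also $w\to1$ in probability and $Q-a=O_P(\sigma)$. Hence (A.1) gives $\|\delta_a-\theta\|^2/\sigma\to\mu/(1-\mu)$ in probability. The squared radius of $\mathcal C_a$ is at least

$$c-\frac{a^2}c=\sigma b_n\frac{c+a}c=\sigma\{2z+o(1)\}.$$

The coverage probability thus tends to one, a contradiction.

**Step 3: the case $\mu\ge2z(1-\mu)$.** Write $e=Q-c$ and $N=T-c+a$, so that $Y-a=N+e+2(c-a)+2L$. If $e<a$, inequality (2.8) follows from $(a-e)(Y-a)\ge aN$, which is equivalent to

$$e+2(c-a)+2L\ge\frac{Ne}{a-e}.$$

Divide by $\sigma$ and put $x_n=z_n-2b_n$. Then $\theta\notin\mathcal C_a$ implies $\zeta\le x_n+d_n$, where

$$d_n=-\sqrt{2u_n}\,\xi S+\{\tau_n(1+\Delta)-\varepsilon b_n\}\frac{\zeta-z_n}{\lambda_n-\varepsilon(\zeta-z_n)}$$

if $\varepsilon(\zeta-z_n)<1/2$, and $d_n=+\infty$ otherwise. Note that $x_n\le-z_n$ and $x_n\to-z$.

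We check the conditions of Lemma B.2. The event $d_n=\infty$ has probability $O(\varepsilon^4)=o(h^2)$. Outside it, $|d_n|\le Ch(1+\xi^2)(1+|\zeta|)$. Markov's inequality with fourth moments gives (a).

On the event $|\zeta-x_n|\le1$ we have $|\partial_\zeta S|\le C\varepsilon$ and

$$\tau_n(1+\Delta)-\varepsilon b_n=h^2\big\{\mu-z(1-\mu)+o(1)(1+\xi^2)\big\},$$

$$\frac{\zeta-z_n}{\lambda_n-\varepsilon(\zeta-z_n)}=-2z+o(1)+O(|\zeta-x_n|).$$

Thus (b) holds with $W=C(1+\xi^2)$, with $A_n$ the value of $-\sqrt{2u_n}\,\xi S/h$ at $\zeta=x_n$, and with

$$A^2=2\mu_0,\qquad B=-2z\{\mu-z(1-\mu)\}.$$

Lemma B.2, Lemma B.1 iii) and $\mu_0\le\mu$ now yield

$$\begin{aligned}
\mathbb P_r(\theta\notin\mathcal C_a)&\le\mathbb P(\zeta\le-z_n)+h^2\varphi(z)(B+z\mu_0)+o(h^2)\\
&\le\alpha-h^2\Big[K_\alpha(1-\mu)+z\varphi(z)\{\mu-2z(1-\mu)\}\Big]+o(h^2).
\end{aligned}$$

Both terms in the square bracket are nonnegative. The first is positive if $\mu<1$, and the second if $\mu=1$. The coverage therefore exceeds $1-\alpha$ for large $n$, a contradiction. ∎

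### A.4 Proof of Theorem 2.5

**Part i).** In case i), $T=\theta'\Sigma^{-1}\theta$. Otherwise, $T$ is distributed as $\nu\,\theta'\Sigma^{-1}\theta/\chi^2_m$; for case iii), see Muirhead (1982, Theorem 3.2.12). Hence $T/a_*\to t$ in probability. Since $R\le T$, (A.2) gives $L/a_*\to0$. Also $Q/a_*\to1$ and $c/a_*\to1$. Thus $Y/a_*\to1+t$, and the claim follows from (2.5).

**Part ii).** We use the standard Bayesian argument. Choose $t'<t$ with $v'=t'/(1+t')>v$, and give $\theta$ the prior $N(0,t'\Sigma)$. Then $\theta-v'X\sim N(0,v'\Sigma)$ is independent of $(X,\hat\Sigma)$.

By Anderson (1955), translating a symmetric convex set cannot increase its measure under a centered normal law. Applying this conditionally on $(X,\hat\Sigma)$ gives

$$\mathbb P(\|\theta-\hat\theta\|^2\le vc)\le\mathbb P(\|\theta-v'X\|^2\le vc)=\mathbb P(v'Q\le vc)\to0 .$$

The coverage requirement therefore implies $\mathbb P(\hat r^2>vc)\ge1-\alpha-o(1)$ under the joint law. The prior probability of $\theta'\Sigma^{-1}\theta\le tp$ tends to one, which completes the proof. ∎

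### A.5 Proof of Theorem 2.6

Put $b=2|z|+1$ and $\kappa=c-b\sigma$. For $a\le2\kappa$, inequality (2.7) implies $\theta\in\mathcal B_a$. Given a sequence of counterexamples, pass to a subsequence on which the limits in Lemma A.1 exist. We have $\lambda\le2$, because $\kappa/a_*\to1$.

If $\omega=0$, part ii) of the lemma gives a contradiction. If $\omega>0$, then

$$(1-2\omega)^2\le v^2\le1+2\omega^2\le(1+\omega)^2.$$

Hence $0\le v-(1-2\omega)\le3\omega$, and

$$zv\le(1-2\omega)z+3\omega|z|<(1-2\omega)z+2\omega b .$$

The lower bound in part i) therefore exceeds $1-\alpha$, also when $v=0$. This is again a contradiction.

For the last assertion, take $\theta'\Sigma^{-1}\theta=\lambda p$. By Section A.4, $w\to\omega=\lambda/(1+\lambda)$ and

$$\frac{\|\delta_a-\theta\|^2}c=\frac{Q-2w(Q+L)+w^2Y}c\to1+\omega(\lambda-2)>1$$

in probability. ∎

### A.6 Proof of Theorem 3.1

Now $p,\nu,\alpha$ are fixed. If the theorem is false, there are sequences $a=a_n\to0$ and $r_n\to r\in[0,\infty]$ with $\mathbb P_{r_n}(\theta\in\mathcal C_a)\le1-\alpha$.

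Put $\gamma=\sqrt{R(1+Q/\nu)}$. Let $g=\gamma$ in cases i) and ii), and $g=\sqrt R$ in case iii). Then (2.4) gives

$$L=\gamma U\sqrt Q,\qquad T=\gamma^2U^2+g^2(1-U^2),\qquad Y=(\sqrt Q+\gamma U)^2+g^2(1-U^2).\tag{A.5}$$

**Step 1: $r<\infty$.** Substitute $Q=c+as$. Let $I_n(s,U)$ be the indicator of (2.8), which now reads

$$(1-s)(Y-a)_+\ge N,\qquad N=T-c+a .$$

Since $\mathbb P(Q\le c)=1-\alpha$,

$$\frac{\mathbb P_{r_n}(\theta\in\mathcal C_a)-(1-\alpha)}a\ge\int_0^\infty f(c+as)\,\mathbb EI_n\,ds-\int_{-c/a}^0f(c+as)\,\mathbb E(1-I_n)\,ds.\tag{A.6}$$

Let $Y_0,T_0,L_0$ be the values of $Y,T,L$ at $Q=c$ and $R=r$. For $|U|<1$ we have $Y_0>0$. Hence $I_n\to\mathbb 1\{s<s_0(U)\}$ for $s\ne s_0(U)$, where

$$s_0(U)=1-\frac{T_0-c}{Y_0}=\frac{2(c+L_0)}{Y_0}.$$

To dominate the second integrand in (A.6), suppose that $s\le-2$ and $I_n=0$. Then $N>0$. With $D=N+a|s|$ we obtain

$$Y\le a+\frac N{|s|}=\frac D{|s|},\qquad T-Q=N+a(|s|-1)\ge\frac D2 .$$

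Here $T$ and $Q$ are bounded, so $Y\ge(\sqrt T-\sqrt Q)^2\ge D^2/C$. It follows that $D\le C/|s|$, and then $Y\le C/s^2$.

On the other hand, $Y\ge r_n(1-U^2)$ by (A.5), and $N>0$ implies $r_n\ge(c-a)/(1+c/\nu)$. Thus $1-U^2\le C/s^2$. For $p\ge3$ the density of $U$ is bounded, so $\mathbb E(1-I_n)\le C/s^2$. The density $f$ is bounded as well.

Dominated convergence shows that the second integral in (A.6) tends to $f(c)\,\mathbb E(s_0)_-<\infty$. By Fatou's lemma, the first has lower limit at least $f(c)\,\mathbb E(s_0)_+$. It remains to show that $\mathbb Es_0>0$.

If $r=0$, then $s_0=2$. If $r>0$, then (A.5) and (B.2) give

$$\tfrac12\{s_0(U)+s_0(-U)\}=2c\,j(U),$$

where $j$ is the function of Lemma B.3 with $x=\sqrt c$, and $g,\gamma$ are evaluated at $Q=c$, $R=r$. Hence $\mathbb Es_0>0$. So (A.6) is positive for large $n$, a contradiction.

**Step 2: $r=\infty$.** Put $h=r_n^{-1/2}$, and write $L=\ell/h$ and $T=t/h^2$. By (2.4), $\ell$ and $t\ge1$ are fixed functions of $(Q,U)$, respectively odd and even in $U$.

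For $Q\le2c$ and large $n$ we have $Y>2a$. Inequality (2.7) with $\kappa=a$ then reads $Q-c\le d$, where, uniformly on this range,

$$d=\frac{2a(L+c-a)}{Y-2a}=M(Q,U)+O(ah^3+a^2h^2),$$

$$M(Q,U)=2ah\frac\ell t+2ah^2\Big(\frac ct-\frac{2\ell^2}{t^2}\Big).$$

Choose $C_1$ with $|d|,|M|\le C_1ah$. If $Q-c<-C_1ah$, then $Q-c\le d$. If $|Q-c|\le C_1ah$, then $M(Q,U)-M(c,U)=O(a^2h^2)$. For a suitable $C_2$, coverage therefore holds whenever

$$Q\le c+M(c,U)-C_2(ah^3+a^2h^2).$$

Condition on $U$ and expand the distribution function of $Q$ at $c$. The term of order $ah$ is odd in $U$ and has mean zero. Hence

$$\mathbb P_{r_n}(\theta\in\mathcal C_a)\ge1-\alpha+2ah^2f(c)\,\mathbb E\Big[\frac ct-\frac{2\ell^2}{t^2}\Big]_{Q=c}+o(ah^2).$$

By (A.5), the expression in square brackets equals $c\,j(U)$, now with $x=0$ and with $g,\gamma$ evaluated at $Q=c$, $R=1$. Its mean is positive by Lemma B.3, a contradiction. ∎

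## B Additional details

The first two lemmas use the setting of Section A.2. We write $\varphi_n$ for the density of $\zeta$.

**Lemma B.1.**

- *i) The densities $\varphi_n$ are uniformly bounded, and $\varphi_n\to\varphi$ and $\varphi_n'\to\varphi'$ locally uniformly. In particular, $z_n\to z$. The variable $\xi$ is symmetric and converges to a standard normal variable, in law and in all moments.*
- *ii) Each fixed absolute moment of $\zeta$, $a_*/Q$ and $(1-U^2)^{-1}$ is bounded for large $n$.*
- *iii) If $\alpha<1/2$, there is a $K_\alpha>0$ such that $\mathbb P(\zeta\le-z_n)\le\alpha-K_\alpha\varepsilon$ for large $n$.*

*Proof.* Differentiating (2.2) gives

$$\frac{\varphi_n'(x)}{\varphi_n(x)}=-\frac x{(1+\varepsilon x)(1+\rho\varepsilon x)},\qquad x>-1/\varepsilon .\tag{B.1}$$

Thus $\varphi_n(x)/\varphi_n(0)\to e^{-x^2/2}$ locally uniformly. For any fixed $\varepsilon_0>0$ and all $\varepsilon\le\varepsilon_0$,

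$$\frac{\varphi_n(x)}{\varphi_n(0)}\le\exp\Big(-\int_0^{|x|}\frac{y\,dy}{(1+\varepsilon_0y)^2}\Big)\le C(1+\varepsilon_0|x|)^{-1/\varepsilon_0^2}.$$

As $\varepsilon_0$ can be arbitrarily small, dominated convergence and (B.1) give the assertions about $\zeta$ in i) and ii). The other assertions there follow from the moment formulas for $U^2\sim\mathrm{Beta}(1/2,(p-1)/2)$ and for chi-square variables.

For iii), let $0<x<1/\varepsilon$. By (B.1),

$$\frac d{dx}\log\frac{\varphi_n(x)}{\varphi_n(-x)}\ge\frac x{1-\varepsilon x}-\frac x{1+\varepsilon x}\ge2\varepsilon x^2 .$$

Hence $\varphi_n(x)\ge(1+2\varepsilon x^3/3)\varphi_n(-x)$. This also holds for $x\ge1/\varepsilon$, where the right side vanishes. Integrating over $x>z_n$ gives

$$\alpha-\mathbb P(\zeta\le-z_n)\ge\tfrac23\varepsilon z_n^3\,\mathbb P(\zeta\le-z_n).$$

We may therefore take $K_\alpha=\alpha z^3/2$. ∎

The next lemma imposes no relation between the rates at which $h$ and $\varepsilon$ vanish. This is what makes the coverage inequalities uniform in $\theta$.

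**Lemma B.2.** *Let $x_n\to x$ and $0<h=h_n\to0$. Let $d_n$ be a function of $(\zeta,\xi)$, possibly infinite. Let $W\ge1$ and $A_n$ be functions of $\xi$, depending on $n$, such that $\mathbb EW^4\le C$, $A_n$ is odd, $|A_n|\le W$ and $\mathbb EA_n^2\to A^2$. Suppose that*

*(a) $\mathbb P(|d_n|>1)=o(h^2)$;*

*(b) for some $B\in\mathbb R$ and $\eta_n\to0$, on the event $|\zeta-x_n|\le1$,*

$$|d_n-hA_n-h^2B|\le\eta_nW\big(h^2+h|\zeta-x_n|\big).$$

*Then*

$$\mathbb P(\zeta\le x_n+d_n)=\mathbb P(\zeta\le x_n)+h^2\varphi(x)\big(B-xA^2/2\big)+o(h^2).$$

*Proof.* Put $D=hA_n+h^2B$, so that $\mathbb ED^4=O(h^4)$. Outside an event of probability $o(h^2)$, both $|d_n|$ and $|D|$ are at most one.

Suppose that this is so, and that exactly one of the inequalities $\zeta-x_n\le d_n$ and $\zeta-x_n\le D$ holds. Then $\zeta-x_n$ lies between $d_n$ and $D$, so (b) applies and gives $|\zeta-x_n|\le ChW$. Applying (b) again yields

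$$|\zeta-x_n-D|\le|d_n-D|\le C\eta_nh^2W^2 .$$

Since $\zeta$ is independent of $\xi$ and has a bounded density, this event has probability $O(\eta_nh^2)$. We may thus replace $d_n$ by $D$.

Now condition on $\xi$ and expand the distribution function of $\zeta$ at $x_n$. This gives

$$\mathbb P(\zeta\le x_n+D)=\mathbb P(\zeta\le x_n)+\varphi_n(x_n)\,\mathbb ED+\tfrac12\varphi'(x)\,\mathbb ED^2+o(h^2).$$

Indeed, by Lemma B.1 the remainder is $o(1)D^2$ on $|D|\le\sqrt h$ and at most $CD^2$ elsewhere, and

$$\mathbb E\big[D^2\,\mathbb 1\{|D|>\sqrt h\}\big]\le\mathbb ED^4/h=O(h^3).$$

Finally, $\mathbb ED=h^2B$, $\mathbb ED^2=h^2A^2+o(h^2)$ and $\varphi'(x)=-x\varphi(x)$. ∎

**Lemma B.3.** *Let $p\ge3$, $x\ge0$ and $0<g\le\gamma$. Put*

$$y(u)=(x+\gamma u)^2+g^2(1-u^2),\qquad j(u)=\frac{g^2(1-u^2)+x^2-\gamma^2u^2}{y(u)\,y(-u)}.$$

*Then $\mathbb Ej(U)>0$, and for $|u|<1$,*

$$\frac{x+\gamma u}{y(u)}+\frac{x-\gamma u}{y(-u)}=2x\,j(u).\tag{B.2}$$

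*Proof.* Identity (B.2) follows by taking a common denominator. If $x\ge\gamma$, then $j>0$ on $(-1,1)$ and there is nothing more to prove.

Let $x<\gamma$. Then $j$ is continuous on $[-1,1]$. It is positive for $|u|<u_0$ and negative for $|u|>u_0$, where $u_0^2=(g^2+x^2)/(g^2+\gamma^2)<1$.

Put $A=(\gamma+g)/2$ and $B=(\gamma-g)/2$. By (B.2),

$$x\int_0^{2\pi}j(\cos\psi)\,d\psi=\operatorname{Re}\int_0^{2\pi}\frac{d\psi}{x+\gamma\cos\psi+ig\sin\psi}=\operatorname{Re}\oint_{|s|=1}\frac{ds}{i(As^2+xs+B)}.$$

Since $0\le B<A$ and $0\le x<A+B$, both roots of the quadratic lie in the open unit disc. The contour can therefore be expanded to infinity, and the integral is zero. Thus $\int_0^{2\pi}j(\cos\psi)\,d\psi=0$ for $0<x<\gamma$, and by continuity also for $x=0$.

The variable $U$ is distributed as $\cos\psi$, where $\psi$ has density proportional to $|\sin\psi|^{p-2}$. Hence $\mathbb Ej(U)$ is a positive multiple of

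$$\int_0^{2\pi}j(\cos\psi)\Big\{|\sin\psi|^{p-2}-(1-u_0^2)^{(p-2)/2}\Big\}\,d\psi .$$

For $p\ge3$ the two factors have the same sign and vanish at only finitely many points. The integral is therefore positive. ∎
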